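# On continuous CR-maps between Shilov boundaries

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

The unit sphere in $\mathbb C^n$, $n>1$, has very few CR-maps into itself. Alexander [2] showed that every non-constant smooth CR-map from a connected open piece of the sphere into the sphere comes from an automorphism of the ball. By Pinchuk and Tsyganov [15] this remains true for maps that are only continuous. For a larger target the picture changes: Dor [6] constructed continuous, nowhere smooth CR-maps from the sphere in $\mathbb C^n$ to the sphere in $\mathbb C^{n+1}$.

For a bounded symmetric domain $D$ the place of the sphere is taken by the Shilov boundary $S$, in general a CR-manifold of higher codimension. The main theorem of Kaup and Zaitsev [11, Theorem 8.5] characterizes the domains without a factor of tube type. In particular, they are exactly the domains for which every smooth CR-diffeomorphism of $S$ comes from $\operatorname{Aut}(D)$. Our aim is to determine what happens when the map is not assumed to be differentiable, injective or globally defined, and when the target may be another Shilov boundary.

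A matrix example shows what has to be expected. Let $S=\{z\in\mathbb C^{p\times q}:z^*z=1\}$ with $p>q>1$, and divide $z$ into blocks with $z_{11}$ square of size less than $q$. Then
$$\begin{pmatrix}z_{11}&z_{12}\\ z_{21}&z_{22}\end{pmatrix}\longmapsto\begin{pmatrix}1&0\\ 0&z_{22}-z_{21}(1+z_{11})^{-1}z_{12}\end{pmatrix}$$
maps a dense open part of $S$ into $S$ and is neither constant nor injective. On $D$ it is the projection onto a boundary component. We call a map *standard* if it is composed of an automorphism, such a projection, and an isomorphism onto a boundary component of the target (Definition 2.7).

The answer depends on one integer. For irreducible $D$ of rank $r$ the CR-dimension of $S$ is $rb$, where $b=b(D)$ vanishes precisely in the tube case. In the example, $b=p-q$. We prove the following in Theorems 6.1 and 6.3.

*Let $D,D'$ be irreducible and $b(D)>0$. If $b(D')\le b(D)$, every continuous CR-map from a domain in $S$ to $S'$ is standard, and in particular rational. If $b(D')>b(D)$, there are such maps that are nowhere smooth.*

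*If $D$ is irreducible and not of tube type, every non-constant continuous CR-map $S\to S$ comes from $\operatorname{Aut}(D)$. If $D$ is any bounded symmetric domain without tube type factor, the same holds for every continuous CR-map from a domain in $S$ to $S$ whose image has an interior point. In both statements the condition on $D$ is necessary.*

The closest earlier results in higher rank assume injectivity or smoothness. Tumanov and Khenkin [18] proved that local CR-homeomorphisms of $S$ extend to automorphisms. Kim and Zaitsev [12] classified the smooth CR-embeddings for domains of type I with $b(D')<2b(D)$, and Gao [8] treated smooth maps from spheres to Shilov boundaries of type I. For holomorphic germs between classical domains, not necessarily immersive, Gao [9] obtained sharp bounds for the rank of a boundary component containing the image. These smooth results also cover cases with $b(D')>b(D)$, where we give no classification. Our proofs treat all types at once, including the exceptional domain of dimension 16.

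Section 2 collects the facts we use about symmetric domains. In section 3 a minimum principle gives a boundary estimate without any properness assumption. It is related to the higher Shilov boundaries of Basener [4] and to the work of Słodkowski [17] on $q$-plurisubharmonic functions. Section 4 classifies holomorphic germs by a weighted expansion in the manner of Chern and Moser [5]. In section 5 we show that continuous CR-maps are analytic somewhere. This uses the theorem of [15] and Pinchuk's scaling method, with a choice of base points suggested by Pansu's differentiability theorem [14]. The main results are proved in section 6.

**Notation.** Inner products $(x|y)$ are linear in the first variable, and $|x|^2=(x|x)$. A domain is a non-empty connected open set, and smooth means $C^\infty$. A continuous map into a complex vector space is a CR-map if its components satisfy the tangential Cauchy-Riemann equations in the sense of distributions. Objects belonging to the target domain $D'$ carry a prime.

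## 2. Preliminaries

For the facts quoted in this section see [7], [13] and [16, Chapter V]. We realize $D$ as the open unit ball of a positive Hermitian Jordan triple $E$ with product $\{xyz\}$. Tripotents satisfy $\{ccc\}=c$, and their Peirce spaces are $E_1(c)$, $E_{1/2}(c)$, $E_0(c)$. The invariant inner product is normalized so that minimal tripotents have length 1. With $r$ the rank of $D$, every $z\in E$ can be written as
$$z=\lambda_1e_1+\dots+\lambda_re_r,\qquad \lambda_1\ge\dots\ge\lambda_r\ge0,\tag{2.1}$$
with orthogonal minimal tripotents $e_j$. Then $D$ is given by $\lambda_1<1$ and $S$ by $\lambda_1=\lambda_r=1$. Also $|z|^2=\sum\lambda_j^2$, and $|(z|c)|\le\lambda_1$ for every minimal tripotent $c$. Automorphisms of $D$ are rational and holomorphic near $\overline D$.

The sets $B=c+(D\cap E_0(c))$, $c$ a tripotent, are the boundary components of $D$. We call them *faces*. They partition $\overline D$ and include $D$ itself and the points of $S$. Each face $B$ is a bounded symmetric domain with Shilov boundary $\overline B\cap S$. A holomorphic map from a connected manifold into $\overline D$ takes its values in a single face.

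Let $D$ be irreducible from now until Lemma 2.8. Every face of positive dimension is irreducible, has the same invariant $b$, and has dimension at least $b+1$. The faces of rank one are euclidean balls of radius 1 and dimension $b+1$. We call their boundaries the *spheres* of $S$. The connected group $\operatorname{GL}(D)^0$ permutes them transitively.

Fix $e\in S$. Then $E=A^{\mathbb C}\oplus V$, where $V=E_{1/2}(e)$ and $A$ is a simple formally real Jordan algebra with unit $e$ and product $x\circ y=\{xey\}$. We write $\Omega$ for its open positive cone, $P$ for its quadratic representation, and $\bar t$ for the conjugation of $A^{\mathbb C}$. Put $R_tv=2\{tev\}$ and $\Phi(v,w)=2\{vwe\}$. For $s,t\in A^{\mathbb C}$ and $v,w\in V$,
$$\begin{gathered}2R_{s\circ t}=R_sR_t+R_tR_s,\qquad R_e=\mathrm{id},\qquad R_t^*=R_{\bar t},\\ (\Phi(v,w)|t)=(v|R_tw),\qquad \{vwv\}=R_{\Phi(v,w)}v.\end{gathered}\tag{2.2}$$
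For an idempotent $p\in A$ let $A_p=P(p)A$ and $V_p=R_pV$. The minimal idempotents $c$ form a compact connected real-analytic manifold spanning $A$, and
$$\dim V_c=b,\qquad R_cR_tR_c=(t|c)R_c,\qquad \Phi(v,w)=(v|w)c\quad(v,w\in V_c).\tag{2.3}$$
So, for $b>0$, the map $R$ is injective and the values of $\Phi$ span $A^{\mathbb C}$.

A frame $e=e_1+\dots+e_r$ of minimal idempotents gives decompositions $V=\bigoplus V_j$ and $A=\bigoplus\mathbb Re_j\oplus\bigoplus_{j<l}A_{jl}$. We write $R_j=R_{e_j}$ and $A_{lj}=A_{jl}$. If $b>0$, then $\dim A_{jl}\ge2$. Every non-zero element of $A_{jl}$ is a multiple of a *normalized* one, that is, of an $x$ with $x^2=e_j+e_l$. For such $x$ the operator $R_x$ interchanges $V_j$ and $V_l$ isometrically and vanishes on the other summands. Moreover $c=(e_j+e_l+x)/2$ is a minimal idempotent with $V_c=\{v+R_xv:v\in V_l\}$.

Since every minimal idempotent $c$ belongs to a frame, it follows that
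$$\Phi(V_c,w)=0\iff R_cR_xw=0\ \text{ for all }x\in A\iff w=0.\tag{2.4}$$
For $v\in V_j$, $w\in V_l$, $j\ne l$, the Peirce rules give $\{vwv\}=0$. Hence by (2.2)
$$(\Phi(v,w)\,|\,\Phi(w,v))=0.\tag{2.5}$$

Put $\rho(t,v)=t+\bar t-\Phi(v,v)$. The Cayley transformation
$$\gamma(t,v)=\big((e-t)\circ(e+t)^{-1},\ \sqrt2\,R_{(e+t)^{-1}}v\big)$$
maps $D$ onto $\mathbb H=\{\rho\in\Omega\}$ and a dense open part of $S$ onto the quadric $N=\{\rho=0\}$. It is biholomorphic near $e$ and $\gamma(e)=0$. We speak of *Siegel coordinates at $e$*. The group $\operatorname{Aut}(\mathbb H)$ contains the *translations*
$$(t,v)\mapsto(t+\Phi(v,u)+s,\ v+u),\qquad (s,u)\in N,$$
which preserve $\rho$, and the linear maps $\Lambda_x(t,v)=(P(x)t,R_xv)$, $x\in\Omega$. It also contains the flows of the vector fields
$$\begin{aligned}X^y(t,v)&=\big(-\Phi(v,R_{\bar t}\,y),\ R_ty-\{vyv\}\big),&&y\in V,\\ Z^x(t,v)&=i\big(P(t)x,\ R_tR_xv\big),&&x\in A.\end{aligned}\tag{2.6}$$

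For an idempotent $p$ let $L_p(t,v)=(P(p)t,R_pv)$, and let $E_p$, $\mathbb H_p$, $N_p$ be the images of $E$, $\mathbb H$, $N$ under this projection. Then $\mathbb H_p$ and $N_p=N\cap E_p$ are the Siegel domain and the quadric of $(A_p,V_p)$, and $\gamma^{-1}(\mathbb H_p)$ is the face with centre $e-p$. In particular, for minimal $c$ the translates of $N_c$ are open parts of spheres. We call $\gamma^{-1}L_p\gamma$ a *face projection*. These are the classical fibrations of $D$ over its boundary components, compare [19]. The cases $p=e$ and $p=0$ give the identity and a constant.

**2.7 Definition.** A map $D\to\overline{D'}$ is *standard* if it has the form $\iota\circ\pi\circ\varphi$, where $\varphi\in\operatorname{Aut}(D)$, $\pi$ is a face projection onto a face $B$, and $\iota$ is a biholomorphic map from $B$ onto a face of $D'$. A continuous map on a domain $U\subset S$ is *standard* if it agrees with such a rational map on a dense open subset of $U$.

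The next lemma is essentially known. For the classical domains, discs as in (i) are constructed in [9].

**2.8 Lemma.** *Let $D$ be a bounded symmetric domain without tube type factor, $U\subset S$ a domain and $e\in U$.*

*(i) Every point of $\overline D$ close to $e$ is the centre of a small analytic disc in $\overline D$ with boundary in $U$.*

*(ii) Every continuous CR-map $f$ on $U$ extends to a map $F$ on a neighbourhood of $e$ in $\overline D$ which is a uniform limit of polynomials. If $f(U)\subset S'$, then $F$ has values in $\overline{D'}$.*

*(iii) A continuous CR-function on $U$ is zero if it vanishes on a non-empty open set. It is constant if its conjugate is also CR.*

**Proof.** For (i) we may assume $D$ irreducible. After a small translation the point is $(x,0)$ in Siegel coordinates, where $x=\sum\lambda_je_j$ with small $\lambda_j\ge0$. Choose $v_j\in V_j$ with $|v_j|^2=2\lambda_j$. The disc
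$$\zeta\mapsto\Big(x+\sum_{j>l}\zeta^{j-l}\Phi(v_j,v_l),\ \sum_j\zeta^jv_j\Big)$$
has centre $(x,0)$ and boundary in $N$. Its preimage under $\gamma$ lies in $\overline D$ by convexity.

By [3], $f$ is a uniform limit of polynomials near $e$. Now (ii) follows from (i), the maximum principle and the convexity of $\overline{D'}$.

Suppose that $e$ is a limit of interior points of the zero set of $f$. By (i), $F$ vanishes on an open subset of $D$, hence everywhere near $e$. So the interior of the zero set is closed in $U$. Finally, if $f$ is real, then $F$ is real by the mean value property, hence constant. This gives (iii). ∎

Clearing denominators and applying (iii), we see that a continuous CR-map on a domain is standard as soon as it is standard on some subdomain.

## 3. A minimum principle

Throughout sections 3–5 the domains $D,D'$ are irreducible, $b>0$ and $b'\le b$.

Let $\Sigma\subset E'$ be the set where $\lambda_{r'}=0$. For matrices it is the variety of matrices of non-maximal rank. In general it is the closure of the orbit of a tripotent $d$ of rank $r'-1$ under the complexification of $\operatorname{GL}(D')^0$. Thus it is an irreducible algebraic variety of codimension $\dim E'_0(d)=b'+1$.

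Let $\delta(w)$ be the euclidean distance from $w$ to $\Sigma$. Clearly $\delta\le\lambda_{r'}$. For $a\in S'$ and $y\in\Sigma$, (2.1) gives $|a-y|^2\ge\sum_j(1-\lambda_j(y))^2\ge1$. Therefore
$$\delta=1\ \text{ on }S',\qquad \operatorname{dist}(w,S')\le\sqrt{r'}\,(1-\delta(w))\ \text{ on }\overline{D'}.\tag{3.1}$$

**3.2 Lemma.** *Let $\ell$ be a real affine function on $E$ such that $Z=\{z\in\overline D:\ell(z)\le\log2\}$ is non-empty. Let $F$ be holomorphic near $Z$ with values in $E'\setminus\Sigma$. Then $u=\log\delta\circ F+\ell$ attains its minimum over $Z$ at a point $z$ with $z\in S$ or $\ell(z)=\log 2$.*

**Proof.** Among the minimum points choose $z_0$ with $|z_0|$ maximal. Suppose that $z_0\notin S$ and $\ell(z_0)<\log2$. The face $B$ containing $z_0$ then has dimension at least $b+1$. Choose $\nu\in E'$ with $F(z_0)-\nu\in\Sigma$ and $|\nu|=\delta(F(z_0))>0$. The analytic set
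$$\{(z,\zeta)\in B\times\mathbb C:\ F(z)-\zeta\nu\in\Sigma\}$$
has dimension at least $(b+2)-(b'+1)\ge1$ at $(z_0,1)$. So it contains a non-constant holomorphic disc $(z(s),\zeta(s))$ centred there. For small $s$ the harmonic function $H(s)=\log|\zeta(s)\nu|+\ell(z(s))$ satisfies
$$H(s)\ge u(z(s))\ge u(z_0)=H(0).$$
Hence $H$ is constant and every $z(s)$ is a minimum point. Then $|z(s)|\le|z(0)|$, so $z(s)$ is constant. Since $H$ is constant, so is $\zeta(s)$, a contradiction. ∎

Let $W\subset E$ be open. We say that a holomorphic map $F:D\cap W\to E'$ *tends to $S'$* if $\operatorname{dist}(F(z),S')\to0$ whenever $z$ converges to a point of $S\cap W$.

**3.3 Proposition.** *Suppose that $F$ tends to $S'$ and $e\in S\cap W$. Then there is a constant $C$ such that, for all $z\in D$ near $e$,*
$$F(z)\in\overline{D'}\qquad\text{and}\qquad\operatorname{dist}(F(z),S')\le C\operatorname{dist}(z,S).$$

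**Proof.** Put $F_\tau(z)=F(\tau z)$ for $\tau<1$. As $\tau\to1$, $\operatorname{dist}(F_\tau,S')\to0$ uniformly on compact subsets of $S\cap W$. Taking means over the boundaries of the discs in 2.8(i) gives the first assertion.

By (3.1) we may shrink $W$ so that $\delta\circ F\ge1/2$. For $a\in S$ put $\ell_a(z)=\operatorname{Re}(a-z|a)$. On $\overline D$ we have $|z|\le|a|$, and hence $|z-a|^2\le2\ell_a(z)$. So there is a constant $M$ such that $Z_a=\{z\in\overline D:M\ell_a(z)\le\log2\}$ lies in $W$ for all $a\in S$ near $e$.

Apply Lemma 3.2 to $F_\tau$ and $M\ell_a$. The function $u$ is non-negative where $M\ell_a=\log2$, and its negative part tends to 0 uniformly on $Z_a\cap S$. In the limit,
$$1-\delta(F(z))\le-\log\delta(F(z))\le M\ell_a(z)\le M\sqrt r\,|z-a|\qquad(z\in D\cap Z_a).$$
Take for $a$ a point of $S$ nearest to $z$ and use (3.1). ∎

**3.4 Corollary.** *In the situation of 3.3, the maps $F_\tau$ converge uniformly on a neighbourhood of $e$ in $\overline D$. In particular, $F$ has continuous CR boundary values in $S'$ near $e$.*

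**Proof.** For $a\in S$ near $e$ and $\tau$ near 1 consider $k(\zeta)=F(\zeta a)$ on the disc $|\zeta-\tau|<1-\tau$. There $|k|^2\le r'$. Parseval's formula and 3.3 give
$$(1-\tau)^2|k'(\tau)|^2\le r'-|k(\tau)|^2\le C(1-\tau)$$
with $C$ independent of $a$. Since $(1-\tau)^{-1/2}$ is integrable, $F_\tau$ converges uniformly on $S$ near $e$. Now apply 2.8(i). ∎

## 4. Holomorphic maps between the quadrics

Give $t$ the weight 2 and $v$ the weight 1. A polynomial map $(g,h)$ is said to have *weight $m$* if $g$ and $h$ are weighted homogeneous of degrees $m+2$ and $m+1$. The vector fields in (2.6) have weights 1 and 2.

Let $F=(g,h)$ be a holomorphic germ with $F(0)=0$ and $F(N)\subset N'$. Complexification gives
$$g(t,v)+\overline{g(s,w)}=\Phi'(h(t,v),h(s,w))\qquad\text{if }t+\bar s=\Phi(v,w).\tag{4.1}$$
Setting $t=s=0$, $w=0$ shows $g(0,v)=0$. So the part of lowest weight in $F$ is a linear map $(\beta t,\eta v)$. By (4.1) it satisfies $\beta(A)\subset A'$ and
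$$\Phi'(\eta v,\eta w)=\beta\,\Phi(v,w).\tag{4.2}$$
For the classical domains this identity between Levi forms is analysed in [12] and [9].

**4.3 Lemma.** *Let $\beta:A\to A'$ and $\eta:V\to V'$ be linear maps satisfying (4.2).*

*(i) For a minimal idempotent $c$, either $\beta c=0$ and $\eta V_c=0$, or $b'=b$ and there is a minimal idempotent $c'$ with $\beta c\in\mathbb R^+c'$ and $\eta V_c=V'_{c'}$.*

*(ii) If $\beta e\in\Omega'$, then $(\beta\times\eta)\circ\Lambda_x=\iota\circ L_p$ for some $x\in\Omega$, some idempotent $p\neq0$, and a linear isomorphism $\iota:E_p\to E'$ of weight 0 with $\iota(\mathbb H_p)=\mathbb H'$ and $\iota(N_p)=N'$.*

**Proof.** (i) Write $\beta c=\sum\lambda_je_j'$ in a frame of $A'$, and let $\eta_j:V_c\to V_j'$ be the components of $\eta$. By (2.3) and (4.2), $|\eta_jv|^2=\lambda_j|v|^2$. So if $\lambda_j\ne0$, then $\lambda_j>0$, $b'=b$ and $\eta_j$ is bijective.

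Suppose this happens for two indices $j\ne l$. The $A'_{jl}$-component of $\Phi'(\eta v,\eta v)$ is
$$\Phi'(\eta_jv,\eta_lv)+\Phi'(\eta_lv,\eta_jv)=0.$$
The summands are orthogonal by (2.5), so both vanish. Polarization gives $\Phi'(V_j',V_l')=0$, contrary to (2.4).

(ii) The operator $R'_{\beta e}=\sum R'_{\beta e_j}$ is invertible, and by (i) its range lies in $\eta V$. Hence $\eta$ is surjective, and $b'=b$. Equation (4.2) says that $\eta^*R'_y\eta=R_{\beta^*y}$ for $y\in A'$. In particular $\beta^*e'\in\overline\Omega$, so $p=P(x)\beta^*e'$ is an idempotent for a suitable $x\in\Omega$.

Replace $(\beta,\eta)$ by $(\beta P(x),\eta R_x)$. Then $\eta^*\eta=R_p$, so $\eta$ is unitary from $V_p$ onto $V'$ and vanishes on $V_p^\perp$. Therefore $\beta^*$ is an injective Jordan homomorphism $A'\to A_p$. By (i), every minimal idempotent $c\in A_p$ satisfies $R_c=\eta^*R'_{c'}\eta$ for some $c'$. Thus $\beta^*$ is an isomorphism onto $A_p$, and in particular isometric. So $\beta$ is its inverse on $A_p$ and vanishes on $A_p^\perp$. Take for $\iota$ the restriction of $\beta\times\eta$ to $E_p$. ∎

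We now linearize (4.1) at $L_p$, $p\ne0$. Let $\mathcal M_m(p)$ be the real vector space of polynomial maps $X=(g,h):E\to E_p$ of weight $m$ with
$$g(t,v)+\overline{g(s,w)}=\Phi(h(t,v),R_pw)+\Phi(R_pv,h(s,w))\quad\text{if }t+\bar s=\Phi(v,w).\tag{4.4}$$
Since the fields (2.6) are tangent to $N$, we have $L_pX^y\in\mathcal M_1(p)$ and $L_pZ^x\in\mathcal M_2(p)$.

**4.5 Proposition.** *We have $\mathcal M_1(p)=\{L_pX^y:y\in V\}$, $\mathcal M_2(p)=\{L_pZ^x:x\in A\}$, and $\mathcal M_m(p)=0$ for $m\ge3$.*

**Proof.** Differentiate (4.4) along the translations. This shows that the derivative in a direction $(ix,0)$, $x\in A$, maps $\mathcal M_m(p)$ to $\mathcal M_{m-2}(p)$, and that for $u\in V$ the operator
$$\nabla_uX=dX\big(\Phi(v,u),u\big)-\big(\Phi(h,R_pu),0\big)$$
maps $\mathcal M_m(p)$ to $\mathcal M_{m-1}(p)$. For $m\ge1$,
$$\nabla_uX=0\ \text{ for all }u\quad\Longrightarrow\quad X=0.\tag{4.6}$$
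Indeed, the part of the second component that is linear in $u$ shows that $h$ is independent of $v$. The conjugate linear part shows that $h$ is independent of $t$, because the values of $\Phi$ span $A^{\mathbb C}$. So $h=0$, and then $g=0$ in the same way.

In Steps 1–3 let $p=e_1$ be minimal and part of a frame. Then $g$ is scalar, $h$ has values in $V_1$, and (4.4) reads
$$g(t,v)+\overline{g(s,w)}=(h(t,v)|w)+(v|h(s,w)).\tag{4.7}$$
Putting $w=0$ gives
$$g(t,v)=-\overline{g(-\bar t,0)}+(v|h(-\bar t,0)).\tag{4.8}$$
For even $m$ we have $h(t,0)=0$, so $g$ depends only on $t$. For $m=0$ it follows that $X=((t|x),\eta v)$ with $x\in A$ and $\eta+\eta^*=R_x$. For odd $m$ we have $g(t,0)=0$, and (4.7) with $t=0$ becomes
$$\big(h(-\Phi(v,w),0)\,\big|\,w\big)=(h(0,v)|w)+\big(v\,\big|\,h(\Phi(w,v),w)\big).\tag{4.9}$$

*Step 1: $m=1$.* Write $h(t,0)=\alpha t$. The terms of (4.9) of degree 2 in $v$ give
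$$(h(0,v)|w)+(v|\alpha\Phi(w,v))=0.$$
So $\alpha$ determines $X$, and $(v|\alpha\Phi(w,v))=0$ whenever $w\perp V_1$. Comparing $v\in V_1$ with $v+w$ gives $\alpha\Phi(w,w)=0$. Hence $\alpha$ vanishes on $A_{e-e_1}$.

Fix $j>1$ and an orthogonal basis of $A_{1j}$ consisting of normalized elements $x_\mu$. Put $\Gamma_\mu=R_{x_\mu}$ and $\alpha_\mu=\alpha x_\mu$. On $V_1\oplus V_j$ we have $\Gamma_\mu\Gamma_\nu+\Gamma_\nu\Gamma_\mu=2\delta_{\mu\nu}$. For $w\in V_j$ and $v\in V_1$ the equation above says $\sum_\mu(\Gamma_\mu w|v)(\alpha_\mu|v)=0$. Thus the tensor $T_w=\sum_\mu\Gamma_\mu w\otimes\alpha_\mu$ is skew. Take its inner product with its transpose and sum over an orthonormal basis of $V_j$:
$$-\sum_w|T_w|^2=\sum_{\mu,\nu}(\Gamma_\nu\alpha_\mu|\Gamma_\mu\alpha_\nu)=2\sum_\mu|\alpha_\mu|^2-\Big|\sum_\mu\Gamma_\mu\alpha_\mu\Big|^2 .$$
So $\alpha$ vanishes on $A_{1j}$ if the vector $\sum\Gamma_\mu\alpha_\mu\in V_j$ is zero. Since also $\alpha e_1\in V_1$, we get $\dim_{\mathbb R}\mathcal M_1(e_1)\le\dim_{\mathbb R}V$. On the other hand, $y\mapsto L_{e_1}X^y$ is injective by (2.4). Hence it is onto $\mathcal M_1(e_1)$.

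*Step 2: $m=2$.* Step 1, applied to $\nabla_uX$, shows that
$$h(t,v)=iR_1R_tYv+h(0,v)$$
for a map $Y:V\to V$, which is unique and complex linear by (2.4). If $Y=0$, all $\nabla_uX$ vanish and $X=0$. For $X=L_{e_1}Z^x$ we have $Y=R_x$. So we must show that $Y\in R_A:=\{R_x:x\in A\}$. We use two properties:

(a) $R_1R_xY+(R_1R_xY)^*\in R_A$ for every $x\in A$.

(b) $(Yv|v)$ is real for $v\in V_c$ and every minimal idempotent $c$.

Property (a) holds because the derivative of $X$ in the direction $(ix,0)$ lies in $\mathcal M_0(e_1)$. For (b), note that $g$ is purely imaginary on $A$ by (4.8). Put $w=v\in V_c$ and $s=t=|v|^2c/2$ in (4.7). Then $\operatorname{Re}(h(t,v)|v)=0$. The term $(h(0,v)|v)$ changes sign when $v$ is replaced by $iv$, while the other term does not. So $(R_1R_cYv|v)=(c|e_1)(Yv|v)$ is real. The $c$ with $(c|e_1)\ne0$ are dense, and (b) follows.

Let $Y_{jl}:V_l\to V_j$ be the blocks of $Y$. By (a) with $x=e_1$, the Hermitian part of $Y_{11}$ is scalar, and each $Y_{1l}$ with $l>1$ is a block of an element of $R_A$. Now take $x\in A_{1j}$ normalized, $j>1$. Then (a) shows that $R_xY_{j1}$ has scalar Hermitian part, and that for $l>1$
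$$Y_{jl}=R_xR_{x'}|_{V_l}\qquad\text{with }x'\in A_{1l}.$$
For $l\ne j$ this equals $2R_{x\circ x'}|_{V_l}$. For $l=j$ it has scalar Hermitian part. By (b), all diagonal blocks are therefore real scalars. After subtracting a suitable $L_{e_1}Z^x$ from $X$ we may assume that $Y_{jl}=0$ for $j\le l$.

Let $j>l$ and let $x\in A_{jl}$ be normalized. By the preceding paragraph, $R_xY_{jl}$ has scalar Hermitian part. By (b), applied to $v+R_xv$ with $v\in V_l$, it is Hermitian. So $R_xY_{jl}$ is a real scalar depending linearly on $x\in A_{jl}$. Since $\dim A_{jl}\ge2$, it vanishes for some $x\ne0$. Hence $Y_{jl}=0$, and $Y=0$.

*Step 3: $m\ge3$.* Let $m=3$ and $q(t)=h(t,0)$. The terms of (4.9) of degree 3 in $v$ give $(v|q(\Phi(w,v)))=0$. With $w=v\in V_c$ we get $R_cq(c)=0$. Applying $R_1$ gives $(c|e_1)q(c)=0$, so $q(c)=0$ for all minimal idempotents $c$.

By Step 2, $\nabla_uX=L_{e_1}Z^x$ for some $x$ depending on $u$. Evaluate the first components at $(c,0)$, using (4.8):
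$$i(x|c)(c|e_1)=(u|q(c))-(q(c)|u)=0.$$
Hence $x=0$, and $X=0$ by (4.6). For $m>3$ use (4.6) and induction.

*Step 4: arbitrary $p=e_1+\dots+e_k$.* The map $L_{e_1}$ sends $\mathcal M_m(p)$ to $\mathcal M_m(e_1)$ and commutes with the operators $\nabla_u$. By Steps 1–3 it suffices to show that it is injective for $m\ge1$. By (4.6) and induction we may take $m=1$.

So let $X\in\mathcal M_1(p)$ with $R_1h=0$. For every $x\in A_p$ the pair $((g|x),R_xh)$ satisfies (4.7). Fix $j$ with $1<j\le k$. Step 1 for $e_j$ gives $L_{e_j}X=L_{e_j}X^y$ for some $y$. If $x\in A_{1j}$ is normalized, then $R_xh=R_xR_jh$ has values in $V_1$. So Step 1 for $e_1$ gives a vector $y'$ with
$$R_xR_jR_ty=R_1R_ty'\qquad(t\in A).$$
For $t\in A_{e-e_1}$ the right side vanishes, and this forces $y\in V_1$. The choice $t=x$ gives $R_jy'=R_xy$. Hence $R_xR_ty=R_tR_xy$ for all $t\in A_{1j}$. For $t\ne0$ orthogonal to $x$ these two operators anticommute, so $y=0$. Thus $h=0$. Finally (4.4) with $w=0$ gives $g(t,v)=-\overline{g(-\bar t,0)}=0$. ∎

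**4.10 Proposition.** *Let $F$ be holomorphic near a point $e\in S$ and map a neighbourhood of $e$ in $S$ into $S'$. Then $F$ is the germ of a standard map.*

**Proof.** By 2.8, $F$ maps the part of $D$ near $e$ into $\overline{D'}$, hence into one face. If that face is a point, $F$ is constant. Otherwise we replace $D'$ by it.

Use Siegel coordinates at $e$ and $F(e)$. For each minimal idempotent $c'$, the function $\zeta\mapsto(g(\zeta e,0)|c')$ vanishes at 0 and has positive real part for small $\zeta$ with $\operatorname{Re}\zeta>0$. So its derivative $(\beta e|c')$ is positive, and $\beta e\in\Omega'$. By Lemma 4.3 we may assume that $N'=N_p$ and that $F-L_p$ contains only terms of positive weight.

If $F\ne L_p$, let $X$ be the non-zero term of lowest weight $m$ in $F-L_p$. By (4.1), $X\in\mathcal M_m(p)$. By 4.5, $m\le2$ and $X=L_p\Xi$ for one of the fields $\Xi$ in (2.6). Then $F\circ\exp(-\Xi)-L_p$ contains only terms of weight greater than $m$. After at most two such steps we arrive at $L_p$. ∎

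## 5. Regularity of continuous CR-maps

We first treat the case where the source is a sphere.

**5.1 Proposition.** *Let $D$ be the ball of dimension $b+1$, and let $f$ be a non-constant continuous CR-map from a domain $U\subset S$ to $S'$. Then $b'=b$, and $f$ extends to a biholomorphic map from $D$ onto a face of $D'$ of rank one.*

**Proof.** By 2.8(iii) we may work near a point $e\in U$. Let $F$ be the extension from 2.8(ii). Replacing $D'$ by a face, we assume that $F$ maps the points of $D$ near $e$ into $D'$. It suffices to show that $D'$ is then a ball of dimension $b+1$. For in that case $f$ is smooth by [15] and extends to a biholomorphic map by [2].

Use Siegel coordinates at $e$ and $f(e)$. Here $t\in\mathbb C$ and $\rho=t+\bar t-|v|^2$. Write $F=(g,h)$ and $\psi=\rho'\circ F$. There is a constant $C$ such that, on $\mathbb H$ near 0 and for all minimal idempotents $c'$,
$$C^{-1}\rho\le(\psi|c')\le C\rho.\tag{5.2}$$
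The upper bound follows from Proposition 3.3. For the lower bound, note that $(\psi|c')=2\operatorname{Re}(g|c')-|R'_{c'}h|^2$ is positive and superharmonic in $t$ on a rectangle $0<\rho<\varepsilon_0$, $|\operatorname{Im}t|<\varepsilon_0$. On the side $\rho=\varepsilon_0$ it has a positive lower bound, uniformly in $c'$ and small $v$. Comparison with the harmonic measure of that side gives the claim.

Next we show that $|\partial_th|^2$ is integrable on $\mathbb H$ near 0. Integrate the identity
$$|\partial_th|^2=-\partial_t\partial_{\bar t}(\psi|e')$$
against $\chi\cdot\theta(\rho/\varepsilon)$. Here $\chi\ge0$ is a fixed cutoff function at the origin, and $\theta\ge0$ is smooth, equal to 0 on $(-\infty,1]$ and to 1 on $[2,\infty)$. The $t$-Laplacian of the test function is $O(\varepsilon^{-2})$ on the strip $\varepsilon\le\rho\le2\varepsilon$ and bounded elsewhere. By (5.2) the integrals stay bounded as $\varepsilon\to0$. Let $I(\sigma)$ be the integral of $|\partial_th|^2$ over the part of $\{\rho=\sigma\}$ near 0. Then $I$ is integrable near $\sigma=0$.

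Put $\Delta_\varepsilon(t,v)=(\varepsilon^2t,\varepsilon v)$, in source and target. For translations $n$ in a small fixed neighbourhood $\mathcal N$ of the identity define
$$F_{n,\varepsilon}=(g_{n,\varepsilon},h_{n,\varepsilon})=\Delta_{1/\varepsilon}\circ n'\circ F\circ n\circ\Delta_\varepsilon,$$
where the translation $n'$ is chosen so that $F_{n,\varepsilon}(1,0)\in\Omega'\times\{0\}$. For small $\varepsilon$ these maps are defined on any given compact set $K\subset\mathbb H$, and they satisfy (5.2) with the same constant. The functions $(g_{n,\varepsilon}|c')$ have positive real part and are bounded at $(1,0)$. Also $|h_{n,\varepsilon}|^2\le2\operatorname{Re}(g_{n,\varepsilon}|e')$. So the family is locally bounded.

We have $\partial_th_{n,\varepsilon}=\varepsilon\,(\partial_th)\circ n\circ\Delta_\varepsilon$. For fixed $z$, the map $n\mapsto n(\Delta_\varepsilon z)$ parametrizes a part of the level set $\rho=\varepsilon^2\rho(z)$ and preserves Lebesgue measure in the coordinates $(\operatorname{Im}t,v)$. Therefore
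$$\int_{\mathcal N}\int_K|\partial_th_{n,\varepsilon}|^2\,dz\,dn\le\varepsilon^2\int_KI(\varepsilon^2\rho(z))\,dz\le C_K\int_0^{C_K\varepsilon^2}I(\sigma)\,d\sigma\longrightarrow0.$$
Exhausting $\mathbb H$ by compact sets, we find $n_j$ and $\varepsilon_j\to0$ such that $F_{n_j,\varepsilon_j}$ converges to a holomorphic map on $\mathbb H$ whose second component is independent of $t$.

Denote the limit again by $(g,h)$. It satisfies (5.2) on all of $\mathbb H$. For fixed $v$ the function $(\psi|c')$ is now harmonic in the half-plane $\rho>0$ and lies between 0 and $C\rho$. So it is a multiple of $\rho$, and $\psi=\rho\,x(v)$ with $x(v)\in\Omega'$. Since $x(v)=\partial_tg$ is holomorphic and real, it is a constant $x$. Taking mixed second derivatives in $v$ gives
$$\Phi'(\eta v,\eta w)=(v|w)\,x,\qquad\text{where }\eta=\partial_vh(1,0).$$
By Lemma 4.3(ii), $\mathbb H'$ is isomorphic to $\mathbb H$. ∎

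For general $D$ we use Bernstein's theorem on separate analyticity, see [10]: *Let $J$ be a compact interval and $G$ a complex neighbourhood of $J$. Suppose that a function on $J^d$ extends holomorphically to $G$ in each variable separately, with modulus at most $M$. Then it extends holomorphically to a complex neighbourhood of $J^d$, with modulus at most $CM$. The neighbourhood and $C$ depend only on $J$, $G$ and $d$.*

**5.3 Proposition.** *Every continuous CR-map $f$ from a domain $U\subset S$ to $S'$ extends holomorphically to a neighbourhood of some point of $U$.*

**Proof.** Use Siegel coordinates in the source, and parametrize $N$ by $t=\Phi(v,v)/2+i\xi$ with $(\xi,v)\in A\times V$. Choose a basis $c_1,\dots,c_d$ of $A$ consisting of minimal idempotents. Each line $\tau\mapsto(\xi+\tau c_j,v)$ lies in a translate of $N_{c_j}$, hence in a sphere. The restriction of $f$ to a sphere is CR by 2.8(ii). So $f$ is real-analytic on all these lines by 5.1.

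In a compact box consider, for large $m$, the set of points $(\xi,v)$ such that all $d$ maps $\tau\mapsto f(\xi+\tau c_j,v)$ extend holomorphically to $|\tau|<1/m$ with norm at most $m$. These sets are closed by Montel's theorem, and they cover the box. By Baire's theorem one of them has an interior point.

Near that point, Bernstein's theorem extends each $f(\cdot,v)$ holomorphically to a fixed complex neighbourhood, with a uniform bound. The extension $\tilde f(\xi,v)$ is continuous by Montel's theorem and uniqueness. The CR-equations for $f$ are
$$\bar\partial_vf\,[u]+\partial_\xi f\,[\tfrac i2\Phi(v,u)]=0\qquad(u\in V),$$
where brackets indicate directional derivatives. After pairing with a test function of $v$, the corresponding expression for $\tilde f$ is holomorphic in $\xi$ and vanishes for real $\xi$. So $\tilde f$ satisfies the same equations. They say that $\tilde f\big(-it+\tfrac i2\Phi(v,v),v\big)$ is holomorphic in $(t,v)$. ∎

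## 6. CR-maps between Shilov boundaries

**6.1 Theorem.** *Let $D,D'$ be irreducible bounded symmetric domains, $D$ not of tube type. The following conditions are equivalent.*

*(i) $b(D')\le b(D)$.*

*(ii) Every continuous CR-map from a domain in $S$ to $S'$ is standard.*

*(iii) For every convex open $W\subset E$ meeting $S$, every holomorphic map $D\cap W\to E'$ that tends to $S'$ is the restriction of a standard map.*

*(iv) Every continuous CR-map from a domain in $S$ to $S'$ is smooth on some non-empty open set.*

*If $b(D')<b(D)$, the maps in (ii) and (iii) are constant.*

**Proof.** (i) ⟹ (ii) follows from Propositions 5.3 and 4.10 and the remark after Lemma 2.8.

(i) ⟹ (iii). By Corollary 3.4 the map has continuous CR boundary values on an open piece of $S$, and these are standard by (ii). By 2.8(i) the map agrees with the standard map on an open subset of $D\cap W$, hence everywhere.

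(iii) ⟹ (ii) follows from Lemma 2.8, and (ii) ⟹ (iv) is clear.

(iv) ⟹ (i). Suppose $b'>b$. By [6] there is a proper holomorphic map $\phi$ from the ball of dimension $b+1$ to the ball of dimension $b+2$ which is continuous on the closure and has no $C^2$-extension to any open piece of the boundary. Its boundary values are nowhere smooth. Regard the second ball as a linear slice of a face of $D'$ of rank one. Let $\pi$ be a face projection of $D$ onto a face of rank one. On $\gamma^{-1}(N)$ it is a CR-submersion into a sphere. So $\phi\circ\pi$ is a continuous, nowhere smooth CR-map into $S'$.

Finally, faces of positive dimension of $D$ and $D'$ cannot be isomorphic if $b'\ne b$. ∎

For globally defined maps the proper face projections disappear.

**6.2 Corollary.** *Under condition 6.1(i), every non-constant continuous CR-map $f:S\to S'$ extends to a biholomorphic map from $D$ onto a face of $D'$.*

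**Proof.** By Proposition 5.1, the image of each sphere of $S$ is a point or a sphere. So it has diameter 0 or 2. The spheres form a connected family and $f$ is uniformly continuous, so this diameter is the same for all of them.

By the theorem, $f$ is equivalent to some $L_p$ with $p\ne0$. For a minimal idempotent $c$, the map $L_p$ is injective on $N_c$ if $c\in A_p$, and constant on $N_c$ if $c\in A_{e-p}$. Hence $p=e$. ∎

The next result strengthens the characterization in [11, Theorem 8.5].

**6.3 Theorem.** *For a bounded symmetric domain $D$, conditions (i) and (ii) are equivalent, and so are conditions (iii) and (iv).*

*(i) No irreducible factor of $D$ is of tube type.*

*(ii) Every continuous CR-map from a domain in $S$ to $S$ whose image has an interior point in $S$ is the restriction of an automorphism of $D$.*

*(iii) $D$ is irreducible and not of tube type.*

*(iv) Every non-constant continuous CR-map $S\to S$ is the restriction of an automorphism of $D$.*

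The proof, given in 6.5, needs a lemma that separates the variables in a product.

**6.4 Lemma.** *Let $D_1\times D_2$ have no tube type factor. Let $D_2$ and $D'$ be irreducible with $b(D')\le b(D_2)$. Let $f:U_1\times U_2\to S'$ be a continuous CR-map, where $U_j$ is a domain in the Shilov boundary of $D_j$. If $f(x_0,\cdot)$ is non-constant for some $x_0\in U_1$, then $f(x,y)$ does not depend on $x$.*

**Proof.** By 6.1, $f(x_0,\cdot)$ is equivalent to some $L_p$ with $p\ne0$, and $L_p$ is injective on all translates of $N_c$ for minimal $c\in A_p$. So through each $y$ in a dense subset of $U_2$ passes a sphere on which $f(x_0,\cdot)$ is non-constant near $y$. It suffices to show that $f(\cdot,y)$ is constant for such $y$.

Choose coordinates in which $y=0$ and the sphere is $N_c$, and use Siegel coordinates at $f(x_0,y)$. For $x$ near $x_0$, the restriction $f_x=(g_x,h_x)$ of $f(x,\cdot)$ to a fixed connected neighbourhood of 0 in $N_c$ is non-constant. By 5.1 it extends to a holomorphic immersion near $0\in E_c$. By Baire's theorem, as in 5.3, there is an open set of such $x$ for which the $f_x$ are holomorphic and uniformly bounded on a fixed ball about 0.

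On this open set, $\kappa_x=\partial_vg_x(0)$ and $\eta_x=\partial_vh_x(0)$ are continuous CR-functions of $x$. Indeed, their values on $w\in V_c$ are uniform limits of difference quotients along the curve $\tau\mapsto(\tau^2\Phi(w,w)/2,\tau w)$ in $N_c$. Differentiate $g_x+\bar g_x=\Phi'(h_x,h_x)$ along this curve and take the part that is complex linear in $w$. This gives
$$\kappa_xw=\Phi'(\eta_xw,h_x(0))\qquad(w\in V_c).$$
A translation of the target moves $f_x(0)$ to 0 without changing $\eta_x$. Hence $\eta_x\ne0$, and by 4.3(i) its range is some $V'_{c'}$. By (2.4), the displayed linear system for the conjugates of the coordinates of $h_x(0)$ has a unique solution. By Cramer's rule these conjugates are CR-functions of $x$.

So $h_x(0)$ is locally constant by 2.8(iii). Then $\overline{g_x(0)}$ is CR as well, and $g_x(0)$ is locally constant. By 2.8(iii) again, $f(\cdot,y)$ is constant on $U_1$. ∎

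**6.5 Proof of Theorem 6.3.** (iii) ⟹ (iv) follows from 6.2, since $D$ is its only face of full dimension.

(ii) ⟹ (i) and (iv) ⟹ (iii). The Shilov boundary of a tube type factor is totally real. So each of its homeomorphisms, analytic or not, induces a CR-homeomorphism of $S$. If $D$ is reducible, keeping one factor and mapping the others to a point gives a non-constant CR-map $S\to S$ that is not injective.

(i) ⟹ (ii). Let $D=D_1\times\dots\times D_k$ with irreducible factors, and put $b_j=b(D_j)$. By Baire's theorem, the given domain contains a product of domains whose image has an interior point. By 2.8(iii) it suffices to consider $f=(f_1,\dots,f_k)$ on this product. By 6.1 and 6.4, each $f_i$ is of one of two kinds:

- a non-constant standard map of a single variable $z_{j(i)}$ with $b_{j(i)}=b_i$;
- a map depending only on the variables $z_j$ with $b_j<b_i$.

We run through the values $m$ of the $b_j$ in increasing order. Suppose that the $f_i$ with $b_i<m$ form an automorphism of the product of the corresponding factors. This automorphism is injective, and the image of $f$ contains a product of open sets. So for some fixed value of these lower variables, the $f_i$ with $b_i=m$ jointly cover an open set. In particular they are all of the first kind.

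These components therefore define a rational self-map of $\prod_{b_j=m}S_j$. The closure of its image is semialgebraic of dimension equal to the generic rank, so this rank is full. Hence $i\mapsto j(i)$ is a permutation, and each of these $f_i$ has an invertible differential at some point. A standard map with this property is an isomorphism $D_{j(i)}\to D_i$. This completes the induction. ∎

**6.6 Remark.** Continuity cannot be replaced by the existence of boundary values almost everywhere. If $\phi$ is a non-constant inner function of the ball [1], then $z\mapsto\phi(z)z$ has bounded measurable CR boundary values in $S$ and is not an automorphism. Also, Corollary 6.2 fails for $b'=b+1$ even for linear maps. Deleting a column maps the isometries in $\mathbb C^{p\times q}$, $p>q>1$, onto those in $\mathbb C^{p\times(q-1)}$ and is not injective.

We close by making Theorem 6.1 explicit. The irreducible domains that are not of tube type have the following invariants and faces of positive dimension.

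**I$_{q,p}$**, $p>q\ge1$. Here $r=q$ and $b=p-q$. The faces are of type I$_{k,k+b}$ with $1\le k\le q$, and the face projections are equivalent to the Schur complement maps of the introduction.

**II$_{2q+1}$**, $q\ge2$. Here $r=q$ and $b=2$. The faces are of type II$_{2k+1}$ with $1\le k\le q$, where II$_3$ is the ball in $\mathbb C^3$.

**V.** Here $r=2$ and $b=4$. The proper faces of positive dimension are balls in $\mathbb C^5$.

Thus, for $b'\le b$, non-constant local continuous CR-maps between different families exist in just two cases. Between type I with $b=2$ and type II they all factor through the sphere in $\mathbb C^3$. Between type I with $b=4$ and type V they all factor through the sphere in $\mathbb C^5$.
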